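\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,braket,dsfont}
\usepackage{hyperref}
\newenvironment{myproof}{\par\noindent\textbf{Proof.}\ }{\hfill$\square$\par\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\id}{\mathds{1}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\proj}[1]{\ket{#1}\!\bra{#1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\title{Geometric measures of quantum nonlocality in high dimension:\\
the isotropic threshold and the maximal nonlocality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the distance from a high-dimensional isotropic state to the set of states that are local in every Bell scenario. The main result is that isotropic states of two qudits become Bell nonlocal at visibility $(2+o(1))\ln d/d$. The best previous bounds were of order $\ln d/d$ from below and $\ln^2 d/d$ from above. Below the threshold we construct an exact local model for all generalized measurements. Above it we give a Bell inequality that is violated by two-outcome projective measurements. The threshold is therefore asymptotically the same for two-outcome, projective and generalized measurements, and it is twice the steering threshold for projective measurements.

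As consequences, we obtain the large-$d$ form of the scenario-independent Hilbert--Schmidt, trace, Hellinger, Bures and relative entropy measures of isotropic states. We also show that the largest relative entropy of nonlocality of any two-qudit state is $\log_2[d/(2\ln d)]+o(1)$, and that maximally entangled states attain it up to $o(1)$.
\end{abstract}

\section{Introduction}

A bipartite state $\rho$ is Bell local when shared randomness can reproduce the statistics of all measurements on its two halves \cite{Bell,Brunner}. Explicitly, for all finite families of positive operator-valued measures (POVMs) $\{M_{a|x}\}$ and $\{N_{b|y}\}$ there must be a local hidden variable (LHV) model,
\begin{equation}
p(a,b|x,y)\equiv\Tr[\rho\, M_{a|x}\otimes N_{b|y}]=\E_\lambda\big[p(a|x,\lambda)\,p(b|y,\lambda)\big].
\label{lhv}
\end{equation}
Separable states are local, and so are some entangled states \cite{Werner,Barrett}. Since the numbers of settings and outcomes are unrestricted, the boundary of the local set is hard to locate even for very symmetric states.

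Zanfardino, Roga, Tartaglione, Takeoka and Illuminati \cite{Zanfardino} proposed to quantify the nonlocality of a state by its distance from the local set. Their main example in arbitrary dimension is the family of isotropic states \cite{Horodecki},
\begin{equation}
\rho_\omega=\omega\proj{\phi^+}+(1-\omega)\frac{\id_d\otimes\id_d}{d^2},\qquad
\ket{\phi^+}=\frac1{\sqrt d}\sum_{i=1}^d\ket{ii}.
\end{equation}
They showed that the closest local state can be taken to be isotropic. All the measures are then fixed by one number, the largest visibility $\omega_d$ at which $\rho_\omega$ is local. As $\omega_d$ was unknown, they used the threshold of the Collins--Gisin--Linden--Massar--Popescu (CGLMP) inequality \cite{CGLMP}, which tends to about $0.67$. This yields only lower bounds on the scenario-independent measures.

To our knowledge, the best bounds on the threshold at large $d$ are the following. For projective measurements, Almeida \emph{et al.} \cite{Almeida} and Wiseman, Jones and Doherty \cite{Wiseman} gave a local model up to
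\begin{equation}
\omega_d^{\rm st}=\frac{1}{d-1}\sum_{k=2}^d\frac1k\sim\frac{\ln d}{d},
\end{equation}
which is the exact steering threshold for these measurements. Almeida \emph{et al.} asked whether this is the true dependence on $d$ for Bell nonlocality. For POVMs, Kotowski and Oszmaniec \cite{Kotowski} proved locality up to $0.02\,\omega_d^{\rm st}$. In the other direction, the Khot--Vishnoi game \cite{KV,BRSW} shows nonlocality above $C\ln^2d/d$ for a constant $C$ \cite{Palazuelos,Cavalcanti}. The same game underlies recent work on many-copy nonlocality \cite{ZhangWangChen}. Neither the order of the threshold nor its asymptotic relation to steering follows from these bounds.

In this work we determine both. Let $\omega_d^{\rm P}$ be the threshold for projective measurements, and $\omega_d^{(2)}$ the threshold for the two-outcome measurements $\{\proj u,\id-\proj u\}$. Clearly $\omega_d\le\omega_d^{\rm P}\le\omega_d^{(2)}$. Our main result is
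\begin{equation}
\lim_{d\to\infty}\frac{d\,\omega_d}{\ln d}
=\lim_{d\to\infty}\frac{d\,\omega_d^{\rm P}}{\ln d}
=\lim_{d\to\infty}\frac{d\,\omega_d^{(2)}}{\ln d}=2 .
\label{main}
\end{equation}
It follows from a new local model (Proposition 1) and a new Bell inequality (Proposition 2).

The model builds on those of Refs.~\cite{Werner,Barrett,Almeida}, in which one party selects an outcome having a large overlap with a hidden vector and the other follows the Born rule. We let both parties play both roles, and an interference term between the two choices doubles the visibility.

The Bell inequality rests on a bound for large rectangles of settings, a route to Bell inequalities developed by Laplante \emph{et al.} \cite{Laplante}. The closest precedent for our bound is the work of Chakrabarti and Regev on the gap-Hamming problem \cite{CR}. They showed that projections of large sets in Gaussian space resemble mixtures of translated normal variables; see also Ref.~\cite{RY}. We need the sharp value of the variance, and we obtain it with Eldan's stochastic localization \cite{Eldan13,Eldan20}. That method was applied to inner products of log-concave vectors in Ref.~\cite{JLV}.

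Section~\ref{sec:def} fixes the local sets and the measures. Section~\ref{sec:model} constructs the local model and Sect.~\ref{sec:bell} the Bell inequality. In Sect.~\ref{sec:iso} we evaluate the measures on isotropic states, and in Sect.~\ref{sec:all} we maximize them over all states. Section~\ref{sec:disc} discusses what remains open. The rectangle bound is proved in Appendix~\ref{app}.

\section{Local sets and geometric measures of Bell nonlocality}
\label{sec:def}

Let $\Lc$ be the set of states satisfying Eq.~\eqref{lhv} in every finite scenario. Let $\Lc^{\rm P}$ and $\Lc^{(2)}$ be the sets obtained by allowing only projective measurements, or only measurements of the form $\{\proj u,\id-\proj u\}$. The three sets $\Lc\subseteq\Lc^{\rm P}\subseteq\Lc^{(2)}$ are compact and convex. They are invariant under local unitaries and contain the separable states. In each case the visibilities $\omega\in[0,1]$ of local isotropic states therefore form a closed interval starting at $0$. Its right endpoint is $\omega_d$, $\omega_d^{\rm P}$ or $\omega_d^{(2)}$, respectively.

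Following Ref.~\cite{Zanfardino}, a measure of nonlocality is $\M(\rho)=\min_{\sigma\in\Lc}D(\rho,\sigma)$. We consider the Hilbert--Schmidt, trace, Hellinger and Bures distances and the relative entropy:
\begin{gather*}
D_{\rm HS}=\|\rho-\sigma\|_2,\qquad D_{\rm Tr}=\tfrac12\|\rho-\sigma\|_1,\qquad
D_{\rm He}=\|\sqrt\rho-\sqrt\sigma\|_2,\\
D_{\rm B}=\big(2-2\|\sqrt\rho\sqrt\sigma\|_1\big)^{1/2},\qquad
D_{\rm Re}=\Tr\rho(\log_2\rho-\log_2\sigma).
\end{gather*}
Throughout, $L=\ln d$. A standard complex Gaussian variable $X$ has $\E|X|^2=1$, and $\ind[\cdot]$ is the indicator of an event.

\section{A local model for generalized measurements}
\label{sec:model}

\subsection{Two auxiliary results}

Fix a finite scenario, and for each setting fix positive probabilities $p_{a|x}$ and $q_{b|y}$. To lighten the notation we suppress the settings. A quantity with index $a$ may depend on $(a,x)$, one with index $b$ may depend on $(b,y)$, and sums run over the outcomes of the current setting.

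We call a real array $k_{ab}$ a \emph{local kernel} if $p_aq_bk_{ab}$ is a nonnegative multiple of a distribution with an LHV model. Local kernels form a convex cone that contains the nonnegative constants. The centered version of an array is
\begin{equation}
k^\circ_{ab}=k_{ab}-\sum_{a'}p_{a'}k_{a'b}-\sum_{b'}q_{b'}k_{ab'}+\sum_{a',b'}p_{a'}q_{b'}k_{a'b'} .
\end{equation}
The first result lets us remove small errors exactly, at the price of a little noise.

\medskip
\noindent{\bf Result 1.} {\it Let $k_{ab}=\langle A_a,B_b\rangle$ for vectors of a real Hilbert space with $\max\|A_a\|\,\max\|B_b\|\le\epsilon$. Then $8\epsilon+k^\circ$ is a local kernel.}
\medskip

\begin{myproof}
We use Grothendieck's inequality in its dual form, with Krivine's bound $K_G<2$ \cite{Krivine}. It says that one half of the matrix of inner products between two finite families in the unit ball of a real Hilbert space is a correlation matrix of random signs. So there are random signs with $\E\,\varsigma_a\varsigma'_b=k_{ab}/(2\epsilon)$. Multiplying all of them by a common fair sign makes their means vanish. Let Alice answer $a$ with probability $p_a[1+\frac12(\varsigma_a-\sum_{a'}p_{a'}\varsigma_{a'})]$, and let Bob do likewise with $q_b$ and $\varsigma'_b$. These responses are nonnegative and normalized. They produce the distribution $p_aq_b[1+k^\circ_{ab}/(8\epsilon)]$.
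\end{myproof}

Let $g_1,g_2$ be independent standard complex Gaussian vectors in $\CC^d$. The second result controls the normalization of the responses for an arbitrary POVM.

\medskip
\noindent{\bf Result 2.} {\it Let $u_a$ be unit vectors with $\sum_ap_a\proj{u_a}\le\id/D$. Let $f:\CC^2\to[0,M]$ be measurable, and let $\mu$ be the common mean of the variables $f_a=f(\braket{g_1|u_a},\braket{g_2|u_a})$. For $0<\theta\le1$ and $\epsilon>0$,}
\begin{equation}
\Pr\Big[\sum_ap_af_a>(1+\theta)\mu+\epsilon\Big]\le e^{-\theta\epsilon D/M}.
\end{equation}

\begin{myproof}
The geometric Brascamp--Lieb inequality \cite{Barthe} has the following Gaussian form. If $g$ is a standard Gaussian vector and $P_i$ are orthogonal projectors with $\sum_ic_iP_i=\id$, $c_i>0$, then
$\E\prod_iH_i(P_ig)^{c_i}\le\prod_i(\E H_i(P_ig))^{c_i}$ for all measurable $H_i\ge0$. The condition $\sum_ic_iP_i\le\id$ suffices, since we can complete the sum with further projectors and give them $H_i=1$.

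Apply this on $\CC^d\oplus\CC^d$ with $P_a=\proj{u_a}\oplus\proj{u_a}$ and $c_a=Dp_a$:
\[
\E\,e^{(\theta D/M)\sum_ap_af_a}\le\big(\E e^{\theta f_a/M}\big)^D
\le\big(1+(e^\theta-1)\mu/M\big)^D\le e^{D\theta(1+\theta)\mu/M}.
\]
Markov's inequality gives the claim.
\end{myproof}

\subsection{The model}

We treat all pure states with moderately flat Schmidt coefficients, as this will be needed in Sect.~\ref{sec:all}.

\medskip
\noindent{\bf Proposition 1.} {\it Let $\kappa_d=2L-21\ln L$, and let $d$ exceed an absolute constant. Let $\ket\psi\in\CC^d\otimes\CC^{d'}$ be a unit vector whose reduced states are $\rho_A\le(L^3/d)\id$ and $\rho_B$. Then
\begin{equation}
\frac{\kappa_d\proj\psi+\id_d\otimes\rho_B}{\kappa_d+d}\in\Lc .
\label{localstate}
\end{equation}
In particular, $\omega_d\ge\kappa_d/(d+\kappa_d)=(2\ln d-O(\ln\ln d))/d$.}
\medskip

\begin{myproof}
Coarse-graining preserves LHV models, so we may assume that all POVM elements have rank one. We discard outcomes of probability zero and write
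\[
M_a=d\,p_a\proj{u_a},\qquad \Tr_B[(\id\otimes N_b)\proj\psi]=q_b\proj{v_b},\qquad t_{ab}=|\braket{u_a|v_b}|^2 ,
\]
with unit vectors $u_a,v_b\in\CC^d$. Then $\sum_ap_a\proj{u_a}=\id/d$ and $\sum_bq_b\proj{v_b}=\rho_A$. The state \eqref{localstate} gives probabilities proportional to $p_aq_b(1+\kappa_dt_{ab})$. We must therefore show that $1+\kappa_dt$ is a local kernel.

\emph{Step 1: an exact identity.} Put $\ell=L-10\ln L$, $X_j=\braket{g_j|u_a}$ and $Y_j=\braket{g_j|v_b}$. Define
\begin{align*}
\varphi_a&=e^\ell\,\ind[|X_1|^2\ge\ell], & \xi_a&=\frac{X_1}{|X_1|}\overline{X_2}, & \alpha_a&=\re\xi_a,\\
\chi_b&=e^\ell\,\ind[|Y_2|^2\ge\ell], & \eta_b&=Y_1\frac{\overline{Y_2}}{|Y_2|}, & \beta_b&=-\re\eta_b .
\end{align*}
Alice can compute the first line from $(g_1,g_2)$, and Bob the second. Both $\alpha_a$ and $\beta_b$ are centered Gaussians of variance $1/2$. Since $|X_1|^2$ is exponentially distributed,
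\[
\E\varphi_a=1,\qquad \E\varphi_a|X_1|^2=\ell+1,\qquad c\equiv\E\varphi_a|X_1|\ge\sqrt\ell ,
\]
and the same holds for $\chi_b$ and $Y_2$.

Let $z=\braket{u_a|v_b}$. The pairs $(X_1,Y_1)$ and $(X_2,Y_2)$ are independent. Given $X_1$, the variable $Y_1$ has mean $zX_1$ and variance $1-t_{ab}$. Given $Y_2$, the variable $X_2$ has mean $\bar zY_2$ and the same variance. Hence
\[
\E\varphi_a\chi_b|\xi_a|^2=\E\varphi_a\chi_b|\eta_b|^2=1+\ell\,t_{ab},\qquad
\E\varphi_a\chi_b\,\overline{\xi_a}\eta_b=(zc)(\bar zc)=c^2t_{ab}.
\]
The substitution $g_1\to ig_1$ fixes $\varphi_a\chi_b$ and multiplies $\xi_a+\eta_b$ by $-i$. The real and imaginary parts of $\xi_a+\eta_b$ therefore contribute equally, and
\begin{equation}
k^{(0)}_{ab}\equiv\E\big[\varphi_a\chi_b(\alpha_a-\beta_b)^2\big]
=\tfrac12\E\big[\varphi_a\chi_b|\xi_a+\eta_b|^2\big]=1+Kt_{ab},\qquad K=\ell+c^2\ge2\ell .
\label{identity}
\end{equation}
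The interference term $c^2$ is the origin of the factor $2$ in Eq.~\eqref{main}.

\emph{Step 2: a nonnegative factorization.} Let $\nu$ be the measure on pairs $(\varsigma,s)\in\{\pm1\}\times[-L,L]$ that equals $2\,ds$ for each sign. Its total mass is $8L$. For $|\alpha|,|\beta|\le L$,
\[
(\alpha-\beta)^2=\int(\varsigma\alpha-s)_+\,\ind[\varsigma\beta<s]\,d\nu .
\]
Put $I_a=\ind[|\alpha_a|\le L]$ and $I'_b=\ind[|\beta_b|\le L]$, and define
\[
f_a=\varphi_aI_a\,(\varsigma\alpha_a-s)_+,\qquad f'_b=\chi_bI'_b\,\ind[\varsigma\beta_b<s].
\]
Both functions take values in $[0,M]$ with $M=2Le^\ell=2d/L^9$, and
\begin{equation}
k^{(1)}_{ab}\equiv\int\E f_af'_b\,d\nu=\E\big[\varphi_a\chi_b(\alpha_a-\beta_b)^2I_aI'_b\big].
\label{k1}
\end{equation}
The means $\mu=\E f_a\le2L$ and $\mu'=\E f'_b\le1$ depend only on $(\varsigma,s)$. For two orthogonal vectors the functions $f$ and $f'$ are independent, so Eqs.~\eqref{identity} and \eqref{k1} give $\int\mu\mu'd\nu\le1$. With $R=(1+1/L)\mu+L^{-3}$ and $R'=(1+1/L)\mu'+L^{-3}$, it follows that
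\[
\mathcal N\equiv\int RR'\,d\nu\le1+O(1/L).
\]

\emph{Step 3: the responses.} The hidden variable is $\lambda=(g_1,g_2,\varsigma,s)$, where $(\varsigma,s)$ has law $RR'\nu/\mathcal N$ and is independent of $(g_1,g_2)$. Let $\bar f=\sum_ap_af_a$ and $\bar f'=\sum_bq_bf'_b$. The responses are
\begin{align*}
p(a|x,\lambda)&=p_a(1+G_a/R), & G_a&=(f_a-\bar f)\,\ind[\bar f\le R],\\
p(b|y,\lambda)&=q_b(1+G'_b/R'), & G'_b&=(f'_b-\bar f')\,\ind[\bar f'\le R'] .
\end{align*}
They are nonnegative and normalized. As in Barrett's model \cite{Barrett}, unused probability is spent on a random outcome. We conclude that
\begin{equation}
\mathcal N+r_a+r'_b+k^{(2)}_{ab}
\label{approx}
\end{equation}
is a local kernel, where $r_a=\int R'\,\E G_a\,d\nu$, $r'_b=\int R\,\E G'_b\,d\nu$ and $k^{(2)}_{ab}=\int\E G_aG'_b\,d\nu$.

\emph{Step 4: removing the errors.} Apply Result 2 with $D=d/L^3$, $\theta=1/L$ and $\epsilon=L^{-3}$. For every setting and every $(\varsigma,s)$, the events $\bar f>R$ and $\bar f'>R'$ each have probability at most $e^{-L^2/2}$. Put $\epsilon_d=Cd^2e^{-L^2/4}=o(1/L)$, with $C$ a sufficiently large absolute constant.

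Since $\E(f_a-\bar f)=0$, we have $|\E G_a|\le Me^{-L^2/2}$ and hence $|r_a|\le\epsilon_d$. Also $\sum_ap_ar_a=0$. Thus $\epsilon_d-r_a$ is a local kernel, coming from a product distribution. The same holds for $\epsilon_d-r'_b$.

Next, let $\mathbf A_a=\varphi_a(\alpha_a^2,\alpha_a,1)$ and $\mathbf B_b=\chi_b(1,-2\beta_b,\beta_b^2)$. Then
\begin{align*}
k^{(0)}_{ab}-k^{(1)}_{ab}&=\E\big[(1-I_a)\mathbf A_a\cdot\mathbf B_b\big]+\E\big[I_a\mathbf A_a\cdot(1-I'_b)\mathbf B_b\big],\\
(k^{(1)})^\circ_{ab}-k^{(2)}_{ab}&=\int\E\big[(f_a-\bar f-G_a)(f'_b-\bar f')\big]d\nu+\int\E\big[G_a(f'_b-\bar f'-G'_b)\big]d\nu .
\end{align*}
Each of these four terms is an $L^2$ inner product of a function of Alice and a function of Bob, and in each the product of the norms is at most $\epsilon_d$. In the first line this follows from H\"older's inequality, because $\mathbf A_a$ and $\mathbf B_b$ have $L^4$ norm $O(d)$, while $I_a$ and $I'_b$ vanish with probability at most $2e^{-L^2}$. In the second line the products of the norms are at most $8LM^2e^{-L^2/4}$.

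The array $k^{(2)}$ is already centered, so the centered versions of the four terms add up to $(k^{(0)})^\circ-k^{(2)}=Kt^\circ-k^{(2)}$. By Result 1, the kernel $32\epsilon_d+Kt^\circ-k^{(2)}$ is local. Adding the three corrections to \eqref{approx}, we find that $\mathcal N+34\epsilon_d+Kt^\circ$ is local.

Finally, $t_{ab}-t^\circ_{ab}=\braket{u_a|\rho_A|u_a}$ is a local kernel, since it comes from the product state $\rho_A\otimes\rho_B$. Hence $1+\kappa t$ is local for all $0\le\kappa\le K/(\mathcal N+34\epsilon_d)$. The right-hand side is at least $2L-20\ln L-O(1)$, which exceeds $\kappa_d$ for large $d$.
\end{myproof}

\section{A Bell inequality for two-outcome measurements}
\label{sec:bell}

The test uses rank-one projectors in a subspace $\CC^n\subset\CC^d$, with $n$ of order $\ln d$. We identify $\CC^n$ with $\R^N$, $N=2n$, and $\CC$ with $\R^2$. A dot denotes the real inner product. The settings $x,y$ range over the unit ball $\mathbb B\subset\CC^n$, and $\vol$ is the Lebesgue measure normalized so that $\vol(\mathbb B)=1$. Define
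\begin{equation}
Z(x,y)=\sqrt N\braket{y|x},\qquad\text{so that}\qquad s\cdot Z=\sqrt N\,x\cdot(sy)\quad\text{for } s\in\CC .
\end{equation}
For uniform $x$ and $y$, the variable $Z$ is asymptotically a standard Gaussian in $\R^2$.

The idea is that on any rectangle $A\times B$ of volume at least $e^{-hn}$, the variable $Z$ still behaves as if it contained independent Gaussian noise of any variance $V<e^{-h}$. Dividing its Laplace transform by $e^{V|s|^2/2}$ should then leave a Laplace transform of a positive measure. Such a transform, evaluated at the points $s_i+s_j$, forms a positive semidefinite matrix. The precise statement follows, and it is proved in Appendix~\ref{app}.

\medskip
\noindent{\bf Result 3.} {\it Fix $h>0$, $0<V<e^{-h}$, $\epsilon>0$, and finitely many $c_i\in\R$ and $s_i\in\R^2$. Let $\mathcal S=\{s_i+s_j\}$ and
\begin{equation}
Q_\epsilon(Z)=\sum_{i,j}c_ic_j\,e^{(s_i+s_j)\cdot Z-V|s_i+s_j|^2/2}+\epsilon\sum_{s\in\mathcal S}\big(1+e^{2s\cdot Z}\big).
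\end{equation}
For all sufficiently large $n$, and all Borel sets $A,B\subseteq\mathbb B$ with $\vol(A)\vol(B)\ge e^{-hn}$, the integral of $Q_\epsilon(Z(x,y))$ over $A\times B$ is nonnegative.}

\medskip
\noindent{\bf Proposition 2.} {\it For every $\kappa>2$ and all sufficiently large $d$, one has $\omega_d^{(2)}<\kappa\ln d/d$.}
\medskip

\begin{myproof}
Since $\beta/\ln(1+\beta)\to1$ as $\beta\to0$, we can fix $\beta>0$, $h$ and $V$ such that
\begin{equation}
\frac{2\beta}{\kappa}<h<\ln(1+\beta),\qquad\frac1{1+\beta}<V<e^{-h}.
\end{equation}
Let $n=\lceil(2L+\ln L)/h\rceil$ and $\omega=\beta n/(d+\beta n)$. For large $d$ we have $n\le d$ and $\omega<\kappa L/d$, so it suffices to show that $\rho_\omega\notin\Lc^{(2)}$.

\emph{The coefficients.} Let $\xi$ be a standard Gaussian vector in $\R^2$ and put $u=1-V$. Gaussian integration gives
\begin{equation}
e^{-V|s|^2/2}\,\E\Big[\big(1+\tfrac\beta2|\xi|^2\big)e^{s\cdot\xi}\Big]
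=\big(1+\beta+\tfrac\beta2|s|^2\big)e^{u|s|^2/2}=\int e^{s\cdot z}\,\varrho(z)\,dz ,
\label{laplace}
\end{equation}
where
\[
\varrho(z)=\Big(1+\beta-\frac\beta u+\frac{\beta|z|^2}{2u^2}\Big)\frac{e^{-|z|^2/2u}}{2\pi u}.
\]
Because $u<\beta/(1+\beta)$, the function $\varrho$ is negative on a disc around the origin.

The exponentials $e^{s\cdot z}$ span a dense subspace of $L^2(|\varrho|\,dz)$. Indeed, a function orthogonal to all of them defines a signed measure whose Laplace transform is entire and identically zero. Approximating the indicator of the disc, we find a finite sum $q(z)=\sum_ic_ie^{s_i\cdot z}$ with $\int q^2\varrho\,dz<0$. By Eq.~\eqref{laplace}, this integral equals $\E[(1+\frac\beta2|\xi|^2)Q_0(\xi)]$. We can thus fix $\epsilon>0$ such that
\begin{equation}
\E\Big[\big(1+\tfrac\beta2|\xi|^2\big)Q_\epsilon(\xi)\Big]=-\gamma<0 .
\label{gamma}
\end{equation}
The terms $\epsilon\,e^{2s\cdot Z}$ make $Q_\epsilon$ bounded below, say $Q_\epsilon\ge-C$. Neither $\gamma$ nor $C$ depends on $d$. For outcomes $0$ and $1$, our Bell functional is
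\begin{equation}
\mathcal I=\iint_{\mathbb B\times\mathbb B}Q_\epsilon(Z(x,y))\;p(1,1|x,y)\;d\!\vol(x)\,d\!\vol(y).
\end{equation}

\emph{The local bound.} In a deterministic strategy, Alice answers $1$ on a set $A$ and Bob on a set $B$. If $\vol(A)\vol(B)\ge e^{-hn}$, then $\mathcal I\ge0$ by Result 3. Otherwise $\mathcal I\ge-Ce^{-hn}$. By convexity, LHV models satisfy
\begin{equation}
\mathcal I\ge-Ce^{-hn}\ge-\frac{C}{d^2\ln d}.
\label{bell}
\end{equation}

\emph{The quantum value.} Let Alice's outcome $1$ be the projector onto $\hat x=x/|x|$, and let Bob's be the projector onto the complex conjugate of $\hat y=y/|y|$. With $\hat Z=Z(\hat x,\hat y)$,
\[
p(1,1|x,y)=\frac{\omega}{d}|\braket{\hat y|\hat x}|^2+\frac{1-\omega}{d^2}
=\frac{1+\frac\beta2|\hat Z|^2}{d(d+\beta n)} .
\]
For uniform $x$ and $y$, we have $|x|,|y|\to1$ in probability. The variable $\hat Z$ is rotation invariant, and $\Pr[|\hat Z|^2>r]=(1-r/N)_+^{n-1}$. This tends to $e^{-r/2}$ and is at most $e^{-r/4}$ for $n\ge2$. So $(Z,\hat Z)$ converges in law to $(\xi,\xi)$ with uniform Gaussian tails. Equation~\eqref{gamma} then gives $d^2\,\mathcal I\to-\gamma$, which violates \eqref{bell} for large $d$.

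\emph{Finitely many settings.} Fix such a $d$. Partition $\mathbb B\setminus\{0\}$ into finitely many cones of small angular diameter. Regard each cone as a single setting, with the projector given by one of its directions. Deterministic strategies are now unions of cones, so \eqref{bell} holds in this finite scenario. By continuity, the violation persists when the partition is fine enough.
\end{myproof}

Propositions 1 and 2, together with $\omega_d\le\omega_d^{\rm P}\le\omega_d^{(2)}$, prove Eq.~\eqref{main}.

\section{Nonlocality of isotropic states}
\label{sec:iso}

The critical isotropic state has overlap
\begin{equation}
F_d=\omega_d+\frac{1-\omega_d}{d^2}=(2+o(1))\frac{\ln d}{d}
\label{Fd}
\end{equation}
with $\ket{\phi^+}$. We now combine Eq.~\eqref{Fd} with the twirling argument of Ref.~\cite{Zanfardino}.

\medskip
\noindent{\bf Proposition 3.} {\it Let $\rho$ be a two-qudit state having overlap $F\ge F_d$ with some maximally entangled state. Then
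\begin{align}
\M_{\rm Tr}(\rho)&\ge F-F_d,\\
\M^2_{\rm He}(\rho),\ \M^2_{\rm B}(\rho)&\ge2-2\sqrt{FF_d}-2\sqrt{(1-F)(1-F_d)},\\
\M_{\rm Re}(\rho)&\ge F\log_2\frac F{F_d}+(1-F)\log_2\frac{1-F}{1-F_d}.
\end{align}
For $\rho=\rho_\omega$ with $\omega\ge\omega_d$ and $F=\omega+(1-\omega)/d^2$, all these bounds are equalities, and $\M_{\rm HS}(\rho_\omega)=\sqrt{1-d^{-2}}\,(\omega-\omega_d)$.}
\medskip

\begin{myproof}
By local unitary invariance we may take the maximally entangled state to be $\ket{\phi^+}$. The $U\otimes U^*$ twirl sends any $\sigma\in\Lc$ to a local isotropic state with the same overlap. Hence $F'=\braket{\phi^+|\sigma|\phi^+}\le F_d$.

The trace, Hellinger and Bures distances and the relative entropy do not increase under the measurement $\{\proj{\phi^+},\id-\proj{\phi^+}\}$. Their values on the distributions $(F,1-F)$ and $(F',1-F')$ decrease in $F'$ for $F'\le F$. This proves the lower bounds. For $\rho=\rho_\omega$ they are attained at $\sigma=\rho_{\omega_d}$, because both states are multiples of the identity on the range of each projector.

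The twirl does not increase the Hilbert--Schmidt distance either, and $\|\rho_\omega-\rho_{\omega'}\|_2=\sqrt{1-d^{-2}}\,|\omega-\omega'|$. This gives the last formula.
\end{myproof}

In particular, for any $\epsilon>0$ and large $d$, every state with overlap above $(2+\epsilon)\ln d/d$ is nonlocal at the single-copy level. The constant $2$ in this criterion cannot be lowered. In the rest of this section we fix $\omega\in(0,1]$ and let $d\to\infty$. By Eq.~\eqref{main}, the expansions are unchanged if $\Lc$ is replaced by $\Lc^{\rm P}$ or $\Lc^{(2)}$.

\subsection{Hilbert--Schmidt and trace distances}

The two measures have the same expansion:
\begin{equation}
\M_{\rm HS}(\rho_\omega),\ \M_{\rm Tr}(\rho_\omega)=\omega-(2+o(1))\frac{\ln d}{d}.
\end{equation}

\subsection{Hellinger and Bures distances}

These measures coincide on isotropic states, and
\begin{equation}
\M^2_{\rm He}(\rho_\omega)=\M^2_{\rm B}(\rho_\omega)=2-2\sqrt{1-\omega}-(2+o(1))\sqrt{\frac{2\omega\ln d}{d}} .
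\end{equation}

\subsection{Relative entropy}

With $h_2$ the binary entropy in bits,
\begin{equation}
\M_{\rm Re}(\rho_\omega)=\omega\log_2\frac{d}{2\ln d}-h_2(\omega)+o(1).
\end{equation}
The measure diverges at every positive visibility. By contrast, the value computed from the CGLMP threshold stays below one bit and vanishes for $\omega\le0.67$.

\section{Arbitrary bipartite states}
\label{sec:all}

We now show that, at the precision of the expansions above, no state lies farther from the local set than $\ket{\phi^+}$ in the trace, Hellinger or Bures distance or in relative entropy.

\medskip
\noindent{\bf Proposition 4.} {\it There are numbers $\Lambda_d=(1+o(1))\,d/(2\ln d)$ such that every state $\rho$ on $\CC^d\otimes\CC^{d'}$ satisfies $\rho\le\Lambda_d\,\sigma$ for some $\sigma\in\Lc$. Consequently, the maxima over two-qudit states are
\begin{gather}
\max_\rho\M_{\rm Re}(\rho)=\log_2\frac d{2\ln d}+o(1),\qquad
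\max_\rho\M_{\rm Tr}(\rho)=1-(2+o(1))\frac{\ln d}d,\\
\max_\rho\M^2_{\rm He}(\rho),\ \max_\rho\M^2_{\rm B}(\rho)=2-(2+o(1))\sqrt{\frac{2\ln d}{d}} .
\end{gather}}

\begin{myproof}
By convexity it suffices to prove the operator inequality for a pure state $\ket\psi$. A pure state of Schmidt rank at most $r$ is bounded above by $r$ times a separable state, since its robustness of entanglement is at most $r-1$ \cite{Vidal}.

Split the Schmidt decomposition as $\ket\psi=\ket{\psi_1}+\ket{\psi_2}$, where $\ket{\psi_2}$ collects the terms whose squared coefficient exceeds $L^2/(2d)$. There are at most $2d/L^2$ such terms. Hence $\proj{\psi_2}\le(2d/L^2)\,\sigma_2$ with $\sigma_2$ separable.

If $\|\psi_1\|^2\ge1/(2L)$, Proposition 1 applies to the normalized vector and gives $\proj{\psi_1}\le(1+d/\kappa_d)\,\sigma_1$ with $\sigma_1\in\Lc$. Otherwise the rank bound gives $\proj{\psi_1}\le(d/2L)\,\sigma_1$ with $\sigma_1$ separable, which implies the same inequality. Now
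\[
\proj\psi\le(1+L^{-1/2})\proj{\psi_1}+(1+L^{1/2})\proj{\psi_2},
\]
and the resulting weights of $\sigma_1$ and $\sigma_2$ add up to $(1+o(1))\,d/(2L)$.

Suppose that $\rho\le\Lambda_d\sigma$. Then $\sigma$ is a mixture containing $\rho$ with weight $1/\Lambda_d$, so $D_{\rm Tr}\le1-1/\Lambda_d$. Operator monotonicity of the logarithm gives $D_{\rm Re}\le\log_2\Lambda_d$. That of the square root gives $\|\sqrt\rho\sqrt\sigma\|_1\ge\Tr\sqrt\rho\sqrt\sigma\ge\Lambda_d^{-1/2}$. These are the required upper bounds. The matching lower bounds are the case $F=1$ of Proposition 3.
\end{myproof}

\section{Discussion and outlook}
\label{sec:disc}

We have located the boundary of the local set along the isotropic line at visibility $(2+o(1))\ln d/d$. This answers the question of Ref.~\cite{Almeida}: the model given there has the right order in $d$, but it falls short of the threshold by a factor that tends to two. It also replaces the scenario-dependent lower bounds of Ref.~\cite{Zanfardino} by asymptotically exact values of the scenario-independent measures.

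The result allows a quantitative comparison of different quantum resources. Twirling shows that the relative entropy from $\ket{\phi^+}$ to the separable states is $\log_2d$. From the value of $\omega_d^{\rm st}$, its relative entropy to the states that are unsteerable by projective measurements is $\log_2(d/\ln d)+o(1)$. Its relative entropy of nonlocality is asymptotically exactly one bit smaller than the latter.

Our statements are asymptotic, and they do not improve the known numerical bounds in small dimensions. Proposition 1 has relative error $O(\ln\ln d/\ln d)$, whereas Proposition 2 gives no rate. The second-order term of the threshold therefore remains open. Our Bell test uses very many settings and events of probability of order $d^{-2}$, so a more economical test would be of interest. It is also a one-sided inequality adapted to white noise, and it does not determine the largest Bell violation ratio studied in Ref.~\cite{Palazuelos}. Werner states with $d\ge3$ and multipartite states are not treated here.

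\appendix
\section{Proof of Result 3}
\label{app}

We reveal a weak noisy observation of each setting and split $y$ into its conditional mean and a remainder $w$. We show that the remainder contributes an approximately Gaussian factor to the conditional Laplace transform of $Z$. A volume estimate then bounds the variance of this factor from below.

\subsection{Setting}

Let $x$ and $y$ be independent and uniform on $A$ and $B$. Put $X=\sqrt Nx$, $Y=\sqrt Ny$, $r_A=\vol(A)^{1/N}$ and $r_B=\vol(B)^{1/N}$. The hypothesis reads $r_A^2r_B^2\ge e^{-h}$. Fix $V'>V$ and $\tau\in(0,1]$ such that
\begin{equation}
V'e^{37\sqrt\tau+h}<1 .
\label{tau}
\end{equation}
Fix also an integer $J$, to be chosen at the end, and put $\delta=\tau/J$. Asymptotic notation refers to $N\to\infty$ with these parameters fixed. All estimates are uniform in $A$ and $B$.

For a tensor $T$, we write $\|T\|$ for its Hilbert--Schmidt norm and $T[c_1,\dots,c_j]$ for its contraction with $j$ vectors. An argument repeated $l$ times is written $c^{\,l}$.

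Let $W$ and $W'$ be independent standard Brownian motions in $\R^N$, independent of $(x,y)$. Define
\[
\Theta_t=tX+W_t,\qquad\Phi_t(\theta)=\ln\E\,e^{\theta\cdot X-t|X|^2/2}.
\]
We use the following standard facts of stochastic localization \cite{Eldan20,EM}. The law of $X$ given $(\Theta_r)_{r\le t}$ depends only on $\Theta_t$. Its density with respect to the law of $X$ is $\exp(\Theta_t\cdot X-t|X|^2/2-\Phi_t(\Theta_t))$. Its mean is $M_t=\nabla\Phi_t(\Theta_t)$ and its covariance is $\Gamma_t=\nabla^2\Phi_t(\Theta_t)$. The martingale $M_t$ satisfies $dM_t=\Gamma_t\,d\widetilde W_t$ for a Brownian motion $\widetilde W$. Since $|M_t|^2\le N$, the It\^o isometry gives
\begin{equation}
\int_0^\infty\E\|\Gamma_t\|^2dt\le N .
\label{ito}
\end{equation}
Moreover $X-M_t=-(W_t-\E[W_t|\Theta_t])/t$. For $t\ge\tau$ and a deterministic vector $c$, it follows that
\begin{equation}
\E\,(c\cdot(X-M_t))^2\le|c|^2/\tau,\qquad\E\,(c\cdot(X-M_t))^6\le960\,|c|^6/\tau^3 .
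\label{moments}
\end{equation}

The same facts hold for $Y$, with $\Theta'_t=tY+W'_t$, $M'_t$ and $\Gamma'_t$. By \eqref{ito} there is a deterministic $t'\in[\tau,2\tau]$ with $\E\|\Gamma'_{t'}\|^2\le N/\tau$. Put
\[
m=M'_{t'}/\sqrt N,\qquad w=y-m .
\]
Then $|m|\le1$ and $|w|\le2$, and $(m,w)$ is independent of $(X,W)$. Also
\begin{equation}
\E[ww^{T}|\Theta'_{t'}]=\Gamma'_{t'}/N,\qquad\E\|\Gamma'_{t'}\|/N\le(\tau N)^{-1/2}.
\label{cov}
\end{equation}
Let $w^*$ be an independent copy of $w$. We have $|w\cdot w^*|\le4$, and $\E(w\cdot w^*)^6=O(N^{-3})$ by \eqref{moments}. For a deterministic tensor $T$ of order $j\ge3$, the Cauchy--Schwarz inequality therefore gives
\begin{equation}
\E\,T[w^{j}]^2=\langle T\otimes T,\E\,w^{\otimes2j}\rangle
\le\|T\|^2\big(\E(w\cdot w^*)^{2j}\big)^{1/2}\le C_\tau4^jN^{-3/2}\|T\|^2 .
\label{spread}
\end{equation}

\subsection{Smoothing the conditional mean}

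Divide $[\tau,2\tau]$ into $J$ intervals of length $\delta$. The increments of $c\cdot M_t$ over these intervals are orthogonal. By \eqref{moments}, their second moments add up to at most $\E(c\cdot(X-M_\tau))^2\le|c|^2/\tau$. Apply this with $c=w$ and $c=iw$, and average over $w$. We find a deterministic $t\in[\tau,2\tau-\delta]$, fixed from now on, such that
\begin{equation}
\E\big((sw)\cdot(M_{t+\delta}-M_t)\big)^2\le\frac{8|s|^2}{\tau J}\qquad\text{for all }s\in\CC .
\label{window}
\end{equation}
With $g$ a standard Gaussian vector in $\R^N$, define
\[
U(z)=\E_g\nabla\Phi_{t+\delta}(z+\sqrt\delta\,g),\qquad\zeta=\Theta_t+\delta X ,
\]
so that $U(\zeta)=\E[M_{t+\delta}|X,W_t]$. Fix $s\in\CC$ and let
\[
\mathcal E(b)=(sw)\cdot\big(U(\zeta+b)-\nabla\Phi_t(\Theta_t+b)\big).
\]
By Jensen's inequality, $\E\,\mathcal E(0)^2$ obeys the bound \eqref{window}.

Take $b=s(m+rw)$ with $r\in[0,1]$. Since $m+rw$ is a convex combination of $m$ and $y$, we have $|b|\le|s|$. The vector $b$ is independent of $(X,W)$, and $\mathcal E(b)$ is obtained from $\mathcal E(0)$ by the shift $W_t\to W_t+b$. The likelihood ratio of this Gaussian shift has second moment $e^{|b|^2/t}$. By the Cauchy--Schwarz inequality,
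\begin{equation}
\E\,|\mathcal E(s(m+rw))|\le C_sJ^{-1/2},\qquad C_s=|s|\,e^{|s|^2/2\tau}\sqrt{8/\tau}.
\label{shift}
\end{equation}

\subsection{Expanding the smoothed mean}

Let $T_{k+1}=\nabla^kU(\zeta)$ for $k\ge0$. These tensors are symmetric, because $U$ is a gradient, and they are functions of $(X,W_t)$.

For a bounded measurable function $H$, the smoothing $\bar H(z)=\E_gH(z+\sqrt\delta g)$ is entire. Parseval's identity for the Hermite expansion reads
\[
\sum_{k\ge1}\frac{\delta^k}{k!}\|\nabla^k\bar H(z)\|^2=\mathrm{Var}_g\,H(z+\sqrt\delta g).
\]
We apply it in two ways. First we sum it over the components of $\nabla\Phi_{t+\delta}$, whose norm is at most $\sqrt N$. Second we take $H=c\cdot\nabla\Phi_{t+\delta}$ for a deterministic $c$. At $z=\zeta$ the variance is then at most $\E[(c\cdot(M_{t+\delta}-X))^2|X,W_t]$, to which \eqref{moments} applies. For $k\ge1$ we obtain
\begin{equation}
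\|T_{k+1}\|^2\le k!\,\delta^{-k}N,\qquad\E\|T_{k+1}[c]\|^2\le k!\,\delta^{-k}|c|^2/\tau .
\label{hermite}
\end{equation}

Now expand
\begin{equation}
(sw)\cdot U(\zeta+sm+rsw)=\sum_{k\ge0}\frac1{k!}\sum_{l=0}^k\binom kl r^{k-l}\;T_{k+1}\big[(sm)^l,(sw)^{k+1-l}\big].
\label{taylor}
\end{equation}
We claim that every contraction with $(k,l)\ne(0,0),(1,0)$ has second moment at most $C^kk!\,N^{-1/2}$, where $C$ depends only on $s$, $\tau$ and $J$.

For $l=0$ and $k\ge2$, condition on $(X,W)$. Multiplication by $s$ is $|s|$ times an orthogonal map, so the claim follows from \eqref{spread} and the first bound in \eqref{hermite}.

For $l\ge1$, the contraction is at most $(2|s|)^{k-1}\|T_{k+1}[sm,sw]\|$ in absolute value. First average over $w$ given $(X,W,\Theta'_{t'})$, using \eqref{cov}. Then average over $(X,W)$ given $\Theta'_{t'}$, using the second bound in \eqref{hermite} with $c=sm$. This gives
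\[
\E\|T_{k+1}[sm,sw]\|^2\le\frac{|s|^2}{N}\,\E\Big[\|T_{k+1}[sm]\|^2\,\|\Gamma'_{t'}\|\Big]
\le|s|^4\,k!\,\delta^{-k}\,\tau^{-3/2}N^{-1/2},
\]
and the claim is proved.

The series $\sum_k2^kC^{k/2}/\sqrt{k!}$ converges. Hence \eqref{taylor} equals $T_1[sw]+r\,T_2[sw,sw]$ up to an error of mean absolute value $O(N^{-1/4})$, uniformly in $r$. Define
\[
\Delta(s)=\Phi_t(\Theta_t+sy)-\Phi_t(\Theta_t+sm)-T_1[sw]-\tfrac12T_2[sw,sw].
\]
The difference of the first two terms is $\int_0^1(sw)\cdot\nabla\Phi_t(\Theta_t+sm+rsw)\,dr$. Together with \eqref{shift}, this yields
\begin{equation}
\E|\Delta(s)|\le C_sJ^{-1/2}+O(N^{-1/4}),
\label{Delta}
\end{equation}
where $C_s$ does not depend on $J$.

\subsection{The variance}

We show that, with probability $1-o(1)$,
\begin{equation}
T_2[sw,sw]\ge V|s|^2\qquad\text{for all }s\in\CC .
\label{variance}
\end{equation}
Note that $T_2=\E[\Gamma_{t+\delta}|X,W_t]$, so $0\le T_2\le N\id$.

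At any fixed time $u\le2\tau$, with probability $1-o(1)$ we have $|W_u|\le2\sqrt{\tau N}$ and hence $|\Theta_u|\le4\sqrt{\tau N}$. When the latter bound holds, the exponent $\Theta_u\cdot z-u|z|^2/2$ varies by at most $9\sqrt\tau N$ over the ball $|z|\le\sqrt N$. The conditional density of $X$ is then at most $e^{9\sqrt\tau N}$ times its original uniform density. The same is true for $Y$.

The entropy of a density is at least minus the logarithm of its supremum. It is also at most the entropy of the Gaussian with the same covariance. The Lebesgue volume of $\sqrt N\,\mathbb B$, raised to the power $2/N$, tends to $2\pi e$. On the event $|\Theta_{t+\delta}|\le4\sqrt{\tau N}$ we therefore have
\[
(\det\Gamma_{t+\delta})^{1/N}\ge(1-o(1))\,e^{-18\sqrt\tau}r_A^2 .
\]
The conditional probability of this event given $(X,W_t)$ tends to $1$ in probability. The function $\det^{1/N}$ is nonnegative and concave on positive semidefinite matrices. By Jensen's inequality, with probability $1-o(1)$,
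\begin{equation}
(\det T_2)^{1/N}\ge e^{-19\sqrt\tau}r_A^2 .
\label{det}
\end{equation}

Condition on values of $(X,W,\Theta'_{t'})$ for which \eqref{det} holds and $|\Theta'_{t'}|\le4\sqrt{\tau N}$. For fixed $s$ with $|s|=1$, the inequality $T_2[sw,sw]\le V'$ confines $y$ to an ellipsoid centered at $m$. The normalized volume of this ellipsoid is $(V'/(\det T_2)^{1/N})^{N/2}$. Its conditional probability is thus at most
\[
e^{9\sqrt\tau N}\,r_B^{-N}\,\big(V'e^{19\sqrt\tau}/r_A^2\big)^{N/2}\le\big(V'e^{37\sqrt\tau+h}\big)^{N/2},
\]
which is exponentially small by \eqref{tau}. Take a union bound over $N^2$ equally spaced points of the unit circle. On that circle the function $s\mapsto T_2[sw,sw]$ is $8N$-Lipschitz. Since $V'>V$, Eq.~\eqref{variance} follows.

\subsection{Conclusion}

Because $s\cdot Z=X\cdot(sy)$, the conditional Laplace transform of $Z$ is
\[
\Lambda(s)\equiv\E\big[e^{s\cdot Z}\,\big|\,\Theta_t,y\big]=e^{\Phi_t(\Theta_t+sy)-\Phi_t(\Theta_t)} .
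\]
By the definition of $\Delta$,
\[
\widetilde\Lambda(s)\equiv e^{-\Delta(s)}\,e^{-V|s|^2/2}\Lambda(s)
=e^{\Phi_t(\Theta_t+sm)-\Phi_t(\Theta_t)}\;e^{T_1[sw]+\frac12(T_2[sw,sw]-V|s|^2)} .
\]
As a function of $s\in\R^2$, the first factor on the right is the Laplace transform of a probability measure. When \eqref{variance} holds, the second is the Laplace transform of a possibly degenerate Gaussian. In that case $\widetilde\Lambda$ is the Laplace transform of a probability measure $\pi$ on $\R^2$, and
\begin{equation}
\sum_{i,j}c_ic_j\widetilde\Lambda(s_i+s_j)=\int\Big(\sum_ic_ie^{s_i\cdot z}\Big)^2d\pi(z)\ge0 .
\label{psd}
\end{equation}

Let $C_0=(\sum_i|c_i|)^2$, and choose $\eta\in(0,1)$ with $C_0\sqrt\eta\le\epsilon$. Let $\mathcal G$ be the event that \eqref{variance} holds and that $|e^{-\Delta(s)}-1|\le\eta$ for all $s$ in the finite set $\mathcal S$. By \eqref{Delta} and Markov's inequality, we can take first $J$ and then $N$ so large that $\Pr[\mathcal G]\ge1-\eta$. Using \eqref{psd} on $\mathcal G$ and the trivial bound on its complement, we get
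\[
\sum_{i,j}c_ic_j\,e^{-V|s_i+s_j|^2/2}\Lambda(s_i+s_j)\ge-C_0\big(\eta+\ind[\mathcal G^c]\big)\sum_{s\in\mathcal S}\Lambda(s).
\]
The left-hand side has mean $\E Q_0(Z)$. By Jensen's inequality, $\E\Lambda(s)^2\le\E e^{2s\cdot Z}$. The Cauchy--Schwarz inequality now gives
\[
\E Q_0(Z)\ge-2C_0\sqrt\eta\sum_{s\in\mathcal S}\big(\E e^{2s\cdot Z}\big)^{1/2}
\ge-\epsilon\sum_{s\in\mathcal S}\big(1+\E e^{2s\cdot Z}\big).
\]
Thus $\E Q_\epsilon(Z)\ge0$, which is Result 3. \hfill$\square$

\begin{thebibliography}{99}
\bibitem{Bell} J. S. Bell, Physics {\bf 1}, 195 (1964).
\bibitem{Brunner} N. Brunner, D. Cavalcanti, S. Pironio, V. Scarani and S. Wehner, Rev. Mod. Phys. {\bf 86}, 419 (2014).
\bibitem{Werner} R. F. Werner, Phys. Rev. A {\bf 40}, 4277 (1989).
\bibitem{Barrett} J. Barrett, Phys. Rev. A {\bf 65}, 042302 (2002).
\bibitem{Zanfardino} G. Zanfardino, W. Roga, G. Tartaglione, M. Takeoka and F. Illuminati, \emph{Geometric measures of quantum nonlocality: characterization, quantification, and comparison by distances and operations}, arXiv:2311.01941.
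\bibitem{Horodecki} M. Horodecki and P. Horodecki, Phys. Rev. A {\bf 59}, 4206 (1999).
\bibitem{CGLMP} D. Collins, N. Gisin, N. Linden, S. Massar and S. Popescu, Phys. Rev. Lett. {\bf 88}, 040404 (2002).
\bibitem{Almeida} M. L. Almeida, S. Pironio, J. Barrett, G. T\'oth and A. Ac\'in, Phys. Rev. Lett. {\bf 99}, 040403 (2007).
\bibitem{Wiseman} H. M. Wiseman, S. J. Jones and A. C. Doherty, Phys. Rev. Lett. {\bf 98}, 140402 (2007).
\bibitem{Kotowski} M. Kotowski and M. Oszmaniec, \emph{Pretty-good simulation of all quantum measurements by projective measurements}, arXiv:2501.09339.
\bibitem{KV} S. A. Khot and N. K. Vishnoi, Proc. 46th IEEE Symposium on Foundations of Computer Science, 53 (2005).
\bibitem{BRSW} H. Buhrman, O. Regev, G. Scarpa and R. de Wolf, Theory Comput. {\bf 8}, 623 (2012).
\bibitem{Palazuelos} C. Palazuelos, \emph{On the largest Bell violation attainable by a quantum state}, J. Funct. Anal. {\bf 267}, 1959 (2014), arXiv:1206.3695.
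\bibitem{Cavalcanti} D. Cavalcanti, A. Ac\'in, N. Brunner and T. V\'ertesi, Phys. Rev. A {\bf 87}, 042104 (2013).
\bibitem{ZhangWangChen} Y.-X. Zhang, P. Wang and J.-L. Chen, \emph{Distillability implies many-copy Bell nonlocality}, arXiv:2612.26335.
\bibitem{Laplante} S. Laplante, M. Lauri\`ere, A. Nolin, J. Roland and G. Senno, \emph{Robust Bell inequalities from communication complexity}, Quantum {\bf 2}, 72 (2018), arXiv:1606.09514.
\bibitem{CR} A. Chakrabarti and O. Regev, SIAM J. Comput. {\bf 41}, 1299 (2012), arXiv:1009.3460.
\bibitem{RY} A. Rao and A. Yehudayoff, \emph{Anti-concentration and the exact gap-Hamming problem}, arXiv:2201.01374.
\bibitem{Eldan13} R. Eldan, Geom. Funct. Anal. {\bf 23}, 532 (2013).
\bibitem{Eldan20} R. Eldan, \emph{Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation}, Probab. Theory Relat. Fields {\bf 176}, 737 (2020).
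\bibitem{JLV} H. Jiang, Y. T. Lee and S. S. Vempala, \emph{A generalized central limit conjecture for convex bodies}, in Geometric Aspects of Functional Analysis (Springer, 2020).
\bibitem{Krivine} J.-L. Krivine, Adv. Math. {\bf 31}, 16 (1979).
\bibitem{Barthe} F. Barthe, Invent. Math. {\bf 134}, 335 (1998); see also J. Bennett, A. Carbery, M. Christ and T. Tao, Geom. Funct. Anal. {\bf 17}, 1343 (2008).
\bibitem{Vidal} G. Vidal and R. Tarrach, Phys. Rev. A {\bf 59}, 141 (1999).
\bibitem{EM} A. El Alaoui and A. Montanari, \emph{An information-theoretic view of stochastic localization}, IEEE Trans. Inf. Theory {\bf 68}, 7423 (2022).
\end{thebibliography}

\end{document}
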